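# The two-weight inequality for the Bergman projection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the pairs of weights for which the Bergman projection of the disc maps $L^p(u)$ into $L^q(v)$, for all $1<p\le q<\infty$. No regularity of the weights is assumed. If $p\le 2\le q$, boundedness is equivalent to the joint Békollé–Bonami condition together with testing the operator and its adjoint on Carleson boxes. For the other exponents there is one more testing condition, which cannot be omitted when $p=q\neq2$. The result transfers to every simply connected proper subdomain of $\mathbb C$.

## 1. Introduction

Let $\Pi f(z)=\int_{\mathbb D}(1-z\bar w)^{-2}f(w)\,dA(w)$ be the Bergman projection. Let $\Pi^+$ be the operator with kernel $|1-z\bar w|^{-2}$. The *two-weight problem* asks for which pairs of weights $\Pi:L^p(u)\to L^p(v)$ is bounded.

### Previous results

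Békollé and Bonami [BB] solved the case $u=v$. Aleman, Pott and Reguera [APR] characterized the two-weight inequality for the positive operator $\Pi^+$ by testing conditions. They deduced a characterization for $\Pi$ when $p=2$ and both $1/u$ and $v$ are squared moduli of analytic functions. They also showed that the joint Berezin condition alone is not sufficient.

There are characterizations under doubling hypotheses (Fang and Wang [FW]) and for regular radial weights (Peláez and Rättyä [PR1]). Brocchi [Br] gave sufficient conditions. The problem for arbitrary weights is recorded as open in [PR2] and, in September 2026, in [DHWW].

The analogous $L^2$ problem for the Hilbert transform was solved by Lacey, Sawyer, Shen and Uriarte-Tuero [LSSU, L], and for general measures by Hytönen [H2]. The corresponding theorems in the plane require side conditions, such as energy conditions [SSU] or that one measure lie on a curve [LSSW].

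### Results

Let $\mathbb T=\mathbb R/\mathbb Z$. Write $z\in\mathbb D$ as $z=(1-y_z)e^{2\pi ix_z}$ with $0<y_z\le1$, and put $x_0=0$. Arcs are half-open. The arc $aI$ is concentric with $I$ and has length $\min(a|I|,1)$. The Carleson box over $I$ and its top half are
$$Q_I=\{z:x_z\in I,\ y_z\le|I|\},\qquad T_I=\{z\in Q_I:y_z>|I|/2\}.$$
We abbreviate $1_I=1_{Q_I}$ and $\mu(I)=\mu(Q_I)$. A *grid* is a rotation $\mathcal D^\xi$, $\xi\in\mathbb T$, of the standard system of dyadic arcs.

Fix $s>1$, not an odd integer, and put
$$K(z,w)=(1-z\bar w)^{-s},\qquad P\mu(z)=\int K(z,w)\,d\mu(w).$$
Let $\sigma,\omega$ be finite positive Borel measures on $\mathbb D$. Let $\mathfrak N$ be the best constant in
$$\|P(f\sigma)\|_{L^q(\omega)}\le \mathfrak N\,\|f\|_{L^p(\sigma)} .$$

For $s=2$, $\sigma=u^{1-p'}dA$ and $\omega=v\,dA$, this is the norm of $\Pi:L^p(u)\to L^q(v)$. Finiteness of the measures is then no restriction: $K$ is close to $1$ when one variable is near $0$, so boundedness forces $v$ and $u^{1-p'}$ to be integrable. The values $s=2+\alpha$ give the standard weighted Bergman projections.

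By duality, $\mathfrak N$ is unchanged when $(\sigma,\omega,p,q)$ is replaced by the *dual quadruple* $(\omega,\sigma,q',p')$. So for $p\le q$ we may assume $q\ge2$.

Define
$$\theta_I=\frac{\sigma(I)}{|I|^s},\qquad t_I=\big(|P(1_I\sigma)|+\theta_I\big)1_{3I},$$
and define $t_I^*$ in the same way from $\omega$. Let $\mathfrak T,\mathfrak T^*$ be the best constants such that, for all arcs $I$,
$$\|t_I\|_{L^q(\omega)}\le\mathfrak T\,\sigma(I)^{1/p},\qquad \|t^*_I\|_{L^{p'}(\sigma)}\le\mathfrak T^*\omega(I)^{1/q'}.$$

If $2<p\le q$, put $\tilde p=p/(p-2)$ and $\tilde q=q/(q-2)$. Let $\mathfrak M$ be the best constant such that, for every grid $\mathcal D$ and every $J\in\mathcal D$,
$$\|m_J\|_{L^{\tilde p}(\sigma)}\le\mathfrak M^2\,\omega(J)^{1/\tilde q},\qquad\text{where}\quad m_J=\sup_{I\in\mathcal D}\frac{1_I}{\sigma(I)}\int_{Q_J}t_I^2\,d\omega .$$
Here and below $0/0=0$. If $p\le2$, put $\mathfrak M=0$.

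**Theorem 1.** *Let $1<p\le q<\infty$ and $q\geq2$. For all finite positive measures $\sigma,\omega$ on $\mathbb D$,*
$$\mathfrak N\approx\mathfrak T+\mathfrak T^*+\mathfrak M,$$
*with constants depending only on $s,p,q$.*

The most important case reads as follows.

**Corollary 2.** *Let $\sigma=u^{-1}dA$ and $\omega=v\,dA$. Then $\Pi:L^2(u)\to L^2(v)$ is bounded if and only if there is $C$ such that, for all arcs $I$,*
$$\sigma(Q_I)\,\omega(Q_I)\le C|I|^4,$$
$$\int_{Q_{3I}}|\Pi(u^{-1}1_{Q_I})|^2\,d\omega\le C\sigma(Q_I),\qquad \int_{Q_{3I}}|\Pi(v1_{Q_I})|^2\,d\sigma\le C\omega(Q_I).$$

If $\psi:\mathbb D\to\Omega$ is conformal, the Bergman projection of $\Omega$ satisfies $((\Pi_\Omega f)\circ\psi)\psi'=\Pi((f\circ\psi)\psi')$. A change of variables, as in [GW], gives the next statement.

**Corollary 3.** *Let $\Omega\subsetneq\mathbb C$ be simply connected and $1<p\le q<\infty$. The norm of $\Pi_\Omega:L^p(u)\to L^q(v)$ is given, up to constants, by Theorem 1 (or its dual form if $q<2$) with $s=2$ and*
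$$\sigma=(u\circ\psi)^{1-p'}|\psi'|^{2-p'}dA,\qquad \omega=(v\circ\psi)|\psi'|^{2-q}dA .$$

The condition $\mathfrak M<\infty$ is not redundant, and Corollary 2 cannot be obtained by passing to $\Pi^+$.

**Theorem 4.** *Let $s=2$. For every $p=q>2$ there are weights with $\mathfrak T+\mathfrak T^*<\infty$ and $\mathfrak N=\infty$. For $p=q=2$ there are weights for which $\Pi$ is bounded and $\Pi^+$ is not.*

We do not treat $q<p$ or odd integers $s$.

### The idea

For an arbitrary measure the doubling inequality $\sigma(Q_I)\le C\sigma(T_I)$ fails. We use it as a stopping rule, and the rule depends only on the masses of the top halves $T_I$. In this it resembles the *dyadic regularization* of Green and Wagner [GW], whose dyadic estimates rest on the disjointness of the top halves and on the same inequality.

- The boxes on which a version of the inequality holds form a Carleson family, because top halves are disjoint.
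- Between two such boxes, most of the mass lies very close to the circle. There $\operatorname{Re}K$ has a fixed sign, so the testing function dominates the corresponding *positive* operator, up to controllable errors (Lemma 10).

This domination replaces the energy conditions of the singular integral theory, and it works for all exponents.

Several other tools are borrowed. Good arcs and the three-term splitting of Section 7 come from Nazarov, Treil and Volberg [NTV]. The averaging argument of Section 5 follows Hytönen [H1]. Quadratic testing conditions were studied by Vuorinen [V], and testing with the exponent $(p/2)'$ appears in Lai and Treil [LT]. Lemma 6 uses the argument behind Sawyer's maximal theorem [Sa]. The expansion in Section 3 is of the kind used by Stroethoff and Zheng [SZ].

## 2. Preliminaries

Implicit constants depend only on $s,p,q$. We write
$$\|(f_i)\|_{\nu,\mu}=\Big\|\Big(\sum_i|f_i|^2\Big)^{1/2}\Big\|_{L^\nu(\mu)},\qquad \langle f\rangle^\mu_I=\frac1{\mu(I)}\int_{Q_I}f\,d\mu,$$
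$$B(f,g)=\iint K(z,w)f(w)g(z)\,d\sigma(w)\,d\omega(z).$$

### The kernel

Let $d(z,w)=|x_z-x_w|+y_z+y_w$, where $|x_z-x_w|$ is the distance in $\mathbb T$. Then $d(z,w)\approx|1-z\bar w|$. Hence $|K|\approx d^{-s}$ and $|\partial_zK|\lesssim d^{-s-1}$.

If $w\notin Q_{3J}$, then $d(\cdot,w)\ge|J|$ on $Q_J$, and it varies there by at most $2|J|$. Suppose that $g$ is supported on $Q_J$ with $\int g\,d\omega=0$, and that $h=0$ on $Q_{3J}$. Then
$$|B(h,g)|\lesssim\|g\|_{L^1(\omega)}\int\frac{|J|\,|h(w)|}{d(z,w)^{s+1}}\,d\sigma(w)\qquad\text{for every }z\in Q_J. \tag{1}$$

Let $\kappa$ be the sign of $\cos(\pi s/2)$, which is nonzero. There are $c_0>0$ and a power of two $\lambda\ge2$, depending only on $s$, such that
$$\kappa\operatorname{Re}K(z,w)\ge c_0\,d(z,w)^{-s}\qquad\text{if}\quad \lambda(y_z+y_w)\le|x_z-x_w|\le1/\lambda. \tag{2}$$
Indeed, in this range $1-z\bar w=\pm2\pi i|x_z-x_w|(1+O(1/\lambda))$. So $\operatorname{Re}K/|K|=\cos(\pi s/2)+O(1/\lambda)$.

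### Grids and martingales

In a grid $\mathcal D$, let $\mathcal D_k$ be the set of arcs of length $2^{-k}$. These have *level* $\ell(I)=k$. Let $I^{(j)}$ be the $j$-th ancestor of $I$. Write $I\sim J$ if $I$ and $J$ have the same level and are equal or adjacent.

We use the *one-third trick*: every arc lies in an arc of $\mathcal D^0\cup\mathcal D^{1/3}$ at most six times as long (see [APR, §2]).

For a finite measure $\mu$ put
$$E_kf=\sum_{I\in\mathcal D_k}\langle f\rangle_I^\mu1_I+f1_{\{y>2^{-k}\}},\qquad D_k=E_{k+1}-E_k,\qquad\Delta_Jf=1_JD_{\ell(J)}f .$$
The operator $E_k$ is the conditional expectation onto the Borel sets that split no box of level $k$. The function $\Delta_Jf$ is supported on $Q_J$, has integral zero, and is constant on the boxes of the two children of $J$.

We use the following standard inequalities for $1<\nu<\infty$; see [Bu, St]. Their constants do not depend on $\mu$.

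* **Doob.** $M^\mu f=\sup_{I\in\mathcal D}\langle|f|\rangle_I^\mu1_I$ is bounded on $L^\nu(\mu)$ and is of weak type $(1,1)$.
* **Burkholder.** The same holds for $Sf=(\sum_k|D_kf|^2)^{1/2}$.
* **Stein.** $\|(\langle f_i\rangle^\mu_{I_i}1_{I_i})\|_{\nu,\mu}\lesssim\|(f_i)\|_{\nu,\mu}$ for any $I_i\in\mathcal D$.
* **Carleson.** Suppose $\mathcal F\subset\mathcal D$ satisfies $\sum_{F'\in\mathcal F,\,F'\subseteq F}\mu(F')\lesssim\mu(F)$ for all $F\in\mathcal F$. Then $\sum_F(\langle|f|\rangle^\mu_F)^\nu\mu(F)\lesssim\|f\|^\nu_{L^\nu(\mu)}$. By duality and Hölder's inequality, also $\|\sum_F\langle|f|\rangle^\mu_F1_F\|_{L^\nu(\mu)}\lesssim\|f\|_{L^\nu(\mu)}$.
* **Burkholder–Rosenthal.** Let $\nu\ge2$, let $(\Sigma_k)$ be any filtration, and let $V_k$ be $\Sigma_{k+1}$-measurable. Then
$$\|(V_k)\|_{\nu,\mu}\lesssim\big\|\big(\mathbb E(|V_k|^2\mid\Sigma_k)^{1/2}\big)\big\|_{\nu,\mu}+\Big(\sum_k\|V_k\|_{L^\nu(\mu)}^\nu\Big)^{1/\nu}.$$
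This is the usual martingale inequality applied to $\pm V_k$ with independent random signs.

## 3. Necessity

We first show that, for every finite family of arcs and all scalars $a_I$,
$$\|(a_It_I)\|_{q,\omega}\lesssim\mathfrak N\,\|(a_I1_I)\|_{p,\sigma}. \tag{3}$$
By the Marcinkiewicz–Zygmund theorem, $f\mapsto P(f\sigma)$ extends to $\ell^2$-valued functions with norm $\lesssim\mathfrak N$. This handles the summand $|P(1_I\sigma)|$ of $t_I$.

For the other summand, let $x_I$ be the centre of $I$ and put
$$\zeta=(1-|I|)e^{2\pi ix_I},\qquad\varphi(z)=\frac{\zeta-z}{1-\bar\zeta z},\qquad k(z)=\frac{(1-|\zeta|^2)^{s/2}}{(1-\bar\zeta z)^s}.$$
Then $|k|\approx|I|^{-s/2}$ on $Q_{3I}$. Write $(1-X)^s=\sum_n\beta_nX^n$, so that $\sum|\beta_n|<\infty$. The standard identity for $1-\varphi(z)\overline{\varphi(w)}$ gives
$$k(z)\overline{k(w)}=\sum_n\beta_n\,\varphi(z)^nK(z,w)\overline{\varphi(w)}^{\,n}.$$
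Put $f_{I,n}=1_I\bar\varphi^{\,n}k/|k|$, so that $|f_{I,n}|\le1_I$. Integrating the identity against $1_I(k/|k|)\,d\sigma$ gives
$$\theta_I1_{3I}\lesssim|k|\int_{Q_I}|k|\,d\sigma\le\sum_n|\beta_n|\,|P(f_{I,n}\sigma)|.$$
Minkowski's inequality and the $\ell^2$-valued bound now yield (3).

Taking a single arc in (3) gives $\mathfrak T\lesssim\mathfrak N$. The same argument for the dual quadruple gives $\mathfrak T^*\lesssim\mathfrak N$.

Now let $p>2$. By monotone convergence we may restrict the supremum in $m_J$ to finitely many $I$. Choose disjoint sets $Z_I\subset Q_I$ with
$$m_J=\sum_I\frac{1_{Z_I}}{\sigma(I)}\int_{Q_J}t_I^2\,d\omega .$$
Let $\phi\ge0$ have norm one in $L^{p/2}(\sigma)$, and put $a_I^2=\sigma(I)^{-1}\int_{Z_I}\phi\,d\sigma$. For $h\ge0$ we have $\int h\sum a_I^21_I\,d\sigma\le\int\phi\,M^\sigma h\,d\sigma$. Hence $\|\sum a_I^21_I\|_{L^{p/2}(\sigma)}\lesssim1$ by Doob's inequality. By Hölder's inequality and (3),
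$$\int\phi\,m_J\,d\sigma=\int_{Q_J}\sum_Ia_I^2t_I^2\,d\omega\lesssim\mathfrak N^2\,\omega(J)^{1/\tilde q}.$$
Thus $\mathfrak M\lesssim\mathfrak N$.

## 4. Consequences of the testing conditions

In Sections 4–7 we assume $\mathfrak C:=\mathfrak T+\mathfrak T^*+\mathfrak M<\infty$.

**Lemma 5.** *We have $\iint|K|\,d\sigma\,d\omega<\infty$. In particular, $B(f,g)$ converges absolutely for bounded $f,g$.*

*Proof.* By the one-third trick,
$$|K(z,w)|\lesssim\sum_{I\in\mathcal D^0\cup\mathcal D^{1/3}}|I|^{-s}1_I(z)1_I(w).$$
We have $\theta_I\omega(I)^{1/q}\le\mathfrak T\sigma(I)^{1/p}$. Since $\sigma$ is finite and $p\le q$, it follows that $\sigma(I)^{1/q'}\omega(I)^{1/q}\le C|I|^s$ for some finite $C$. With $\tau=q'-1\in(0,1]$, Hölder's inequality gives
$$\sum_{I\in\mathcal D_k}\frac{\sigma(I)\omega(I)}{|I|^s}\le C^{q'}2^{-ks\tau}\sum_{I\in\mathcal D_k}\omega(I)^{1-\tau}\le C^{q'}2^{-k(s-1)\tau}\omega(\mathbb D)^{1-\tau}.$$
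This is summable in $k$ because $s>1$. ∎

In the rest of this section all families are finite, and families indexed by $i$ may have repetitions.

**Lemma 6.** *If $I_i,J_i$ belong to one grid and $a_i\geq0$, then*
$$\big\|\big(a_i(\langle t_{I_i}^2\rangle^\omega_{J_i})^{1/2}1_{J_i}\big)\big\|_{q,\omega}\lesssim\mathfrak C\,\|(a_i1_{I_i})\|_{p,\sigma}.$$

*Proof.* Suppose $p\le2\le q$. By the inequalities of Minkowski and Jensen, the square of the left side is at most
$$\sum_ia_i^2\|t_{I_i}\|^2_{L^q(\omega)}\le\mathfrak T^2\sum_i\|a_i1_{I_i}\|_{L^p(\sigma)}^2\le\mathfrak T^2\|(a_i1_{I_i})\|^2_{p,\sigma}.$$

Suppose $p>2$. Let $h\ge0$ have norm one in $L^{\tilde q}(\omega)$, and put $H=\sup_J\langle h\rangle^\omega_Jm_J$. Then
$$\int h\sum_ia_i^2\langle t_{I_i}^2\rangle^\omega_{J_i}1_{J_i}\,d\omega=\sum_ia_i^2\langle h\rangle^\omega_{J_i}\int_{Q_{J_i}}t_{I_i}^2\,d\omega\le\int H\sum_ia_i^21_{I_i}\,d\sigma .$$
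So it suffices to show $\|H\|_{L^{\tilde p}(\sigma)}\lesssim\mathfrak M^2$.

Let $\mathcal G$ be the family of principal arcs of $h$. It starts with $\mathbb T$, and the children of $G\in\mathcal G$ are the maximal $J\subset G$ with $\langle h\rangle^\omega_J>2\langle h\rangle^\omega_G$. This family satisfies the Carleson condition for $\omega$, and $H\le2\sup_{G\in\mathcal G}\langle h\rangle_G^\omega m_G$. Since $\tilde q\le\tilde p$,
$$\|H\|_{L^{\tilde p}(\sigma)}\le2\Big(\sum_G\big(\langle h\rangle^\omega_G\|m_G\|_{L^{\tilde p}(\sigma)}\big)^{\tilde q}\Big)^{1/\tilde q}\le2\mathfrak M^2\Big(\sum_G(\langle h\rangle^\omega_G)^{\tilde q}\omega(G)\Big)^{1/\tilde q}\lesssim\mathfrak M^2.\qquad∎$$

If $\mathbb T\in\mathcal F\subset\mathcal D$, the *generation* of $F\in\mathcal F$ is the number of members of $\mathcal F$ that strictly contain it.

**Proposition 7.** *The following hold for $(\sigma,\omega,p,q)$ and also for the dual quadruple.*

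**(A)** *For arbitrary arcs $I_i$,*
$$\sum_i|I_i|^{-s}\int_{Q_{I_i}}|f_i|\,d\sigma\int_{Q_{I_i}}|g_i|\,d\omega\lesssim\mathfrak C\,\|(f_i)\|_{p,\sigma}\|(g_i)\|_{q',\omega}.$$

**(B)** *For arcs $I_i\sim J_i$ in one grid,*
$$\sum_i|a_ib_iB(1_{I_i},1_{J_i})|\lesssim\mathfrak C\,\|(a_i1_{I_i})\|_{p,\sigma}\|(b_i1_{J_i})\|_{q',\omega}.$$

**(C)** *Let $\mathbb T\in\mathcal F\subset\mathcal D$, $n\ge1$ and $\alpha_F\ge0$. Suppose that $v_F$ is supported on $Q_F$ and is constant on the box of each member of $\mathcal F$ lying $n$ generations below $F$. Suppose also that $\|v_F\|_{L^\nu(\omega)}\lesssim\alpha_F\|1_Ft_F\|_{L^\nu(\omega)}$ for $\nu=2$ and $\nu=q$. Then*
$$\|(v_F)\|_{q,\omega}\lesssim n\,\mathfrak C\,\Big\|\sum_F\alpha_F1_F\Big\|_{L^p(\sigma)}.$$

*Proof.* Statements (A) and (B) are unchanged on passing to the dual quadruple, so we prove them for the original one.

(A) By the one-third trick we may assume that all $I_i$ lie in one grid. The sum is then at most
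$$\|(\langle|f_i|\rangle^\sigma_{I_i}\theta_{I_i}1_{I_i})\|_{q,\omega}\,\|(g_i)\|_{q',\omega}.$$
Since $\theta_I\le t_I$ on $Q_I$, Lemma 6 and Stein's inequality finish the proof.

(B) If $I\sim J$, then $Q_J\subset Q_{3I}$. So $|B(1_I,1_J)|\le(\langle t_I^2\rangle^\omega_J)^{1/2}\omega(J)$. Apply the Cauchy–Schwarz and Hölder inequalities and Lemma 6.

(C) Put $\Phi=\sum\alpha_F1_F$. Testing gives
$$\Big(\sum_F\|v_F\|^p_{L^q(\omega)}\Big)^{1/p}\lesssim\mathfrak C\Big(\sum_F\alpha_F^p\sigma(F)\Big)^{1/p}\le\mathfrak C\|\Phi\|_{L^p(\sigma)}. \tag{4}$$
If $p\le\min(2,q)$, the left side of (4) dominates $\|(v_F)\|_{q,\omega}$ by Minkowski's inequality. This case includes the dual quadruple, since $q'\le\min(2,p')$.

Now let $2<p\le q$, and fix $0\le m<n$. Let $V_k$ be the sum of the $v_F$ of generation $m+kn$; these have disjoint supports. Let $\Sigma_k$ consist of the Borel sets that split no box $Q_F$ of that generation. Then $V_k$ is $\Sigma_{k+1}$-measurable, and
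$$\mathbb E(|V_k|^2\mid\Sigma_k)\lesssim\sum_{F\text{ of generation }m+kn}\alpha_F^2\langle t_F^2\rangle^\omega_F1_F .$$
Apply the Burkholder–Rosenthal inequality. Its first term is bounded by Lemma 6, and its second by (4). Then sum over $m$. ∎

We also need a version of (A) with tails. Put
$$\mathsf P_I(\phi)=\sum_{n\ge1}3^{-n}|3^nI|^{-s}\int_{Q_{3^nI}}|\phi|\,d\sigma .$$
If $z\in Q_I$ and $w\notin Q_{3^nI}$, then $d(z,w)\ge3^{n-1}|I|$. Hence
$$|I|^{-s}\int_{Q_{3I}}|\phi|\,d\sigma+\int_{\mathbb D\setminus Q_{3I}}\frac{|I|\,|\phi(w)|}{d(z,w)^{s+1}}\,d\sigma(w)\lesssim\mathsf P_I(\phi),\qquad z\in Q_I. \tag{5}$$
For fixed $n$, apply (A) to the arcs $3^nI$ and the functions $\phi_{\ell(I)}1_{3^nI}$ and $\psi_I$. The arcs $3^nI$ of one level overlap at most $3^n$ times, which costs a factor $3^{n/2}$. Summing against $3^{-n}$ gives
$$\sum_{I\in\mathcal D}\mathsf P_I(\phi_{\ell(I)})\int_{Q_I}|\psi_I|\,d\omega\lesssim\mathfrak C\,\|(\phi_k)\|_{p,\sigma}\|(\psi_I)\|_{q',\omega}. \tag{6}$$

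From now on the hypotheses enter only through Lemma 5, Proposition 7, inequality (6), and testing on $I=\mathbb T$. So **everything in Sections 5–7 also holds for the dual quadruple.**

## 5. Reduction to good arcs

By density and Fatou's lemma it suffices to prove
$$|B(f,g)|\lesssim\mathfrak C\|f\|_{L^p(\sigma)}\|g\|_{L^{q'}(\omega)} \tag{7}$$
for bounded $f,g$ supported in $\{y>2^{-N}\}$, with $N$ arbitrary. Martingale operators applied to $f$ are taken with respect to $\sigma$, and those applied to $g$ with respect to $\omega$. In every grid $E_Nf=f$ and $E_Ng=g$, so
$$B(f,g)=B(E_0f,E_0g)+\sum_{l<N}\big[B(D_lf,D_lg)+B(E_lf,D_lg)+B(D_lf,E_lg)\big]. \tag{8}$$

Call $(g_J)_{\ell(J)<N}$ a *difference family* if each $g_J$ is bounded and $g_J=\Delta^\omega_Jg_J$. For such a family we write $G=(\sum_J|g_J|^2)^{1/2}$ and $\|g_J\|_1=\|g_J\|_{L^1(\omega)}$.

**Lemma 8.** *Let each $\phi_l$ be bounded and constant on every box of level $l+1$. For every difference family,*
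$$\sum_J|B(\phi_{\ell(J)},g_J)|\lesssim\mathfrak C\,\|(\phi_l)\|_{p,\sigma}\|G\|_{L^{q'}(\omega)}.$$

*Proof.* Let $l=\ell(J)$. From $Q_J\times Q_{3J}$ remove the products $Q_{J'}\times Q_{I'}$, where $J'$ is a child of $J$ and $I'\sim J'$. On what remains, $d\ge|J|/2$. Using (1) for $w\notin Q_{3J}$, and then (5), we obtain
$$|B(\phi_l,g_J)|\lesssim\mathsf P_J(\phi_l)\|g_J\|_1+\sum_{J',I'}|a_{I'}b_{J'}B(1_{I'},1_{J'})|.$$
Here $a_{I'}$ and $b_{J'}$ are the values of $\phi_l$ on $Q_{I'}$ and of $g_J$ on $Q_{J'}$. Sum over $J$ using (6) and (B). Each arc occurs at most three times as $I'$ and at most three times as $J'$. ∎

Let $\gamma=1/(2s+2)$. Fix an integer $r$ such that
$$2^{r(1-\gamma)}\ge4\lambda,\qquad 4\sum_{j\ge r}2^{-\gamma j}\le\tfrac12 .$$
Call $J\in\mathcal D^\xi$ *good* if
$$\operatorname{dist}(J,\partial J^{(j)})\ge2^{j(1-\gamma)}|J|\qquad\text{for } r\le j\le\ell(J),$$
where $\partial\mathbb T=\{\xi\}$. For a given $j$, this fails for at most a fraction $4\cdot2^{-\gamma j}$ of the arcs of a level. So the fraction $\pi_l$ of good arcs in $\mathcal D^\xi_l$ is at least $1/2$.

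If $J$ is good, $j\ge r$ and $I=J^{(j)}\neq\mathbb T$, then
$$d(z,w)\ge2^{j(1-\gamma)}|J|=2^{-j\gamma}|I|\ge4\lambda|J|\qquad(z\in Q_J,\ w\notin Q_I). \tag{9}$$
In particular $Q_{3J}\subset Q_I$.

**Proposition 9.** *If $(g_J)$ is a difference family and $g_J=0$ unless $J$ is good, then*
$$\Big|\sum_JB(E_{\ell(J)}f,g_J)\Big|\lesssim\mathfrak C\,\|f\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}.$$

*Proof of (7), assuming Proposition 9.* Average (8) over $\xi\in\mathbb T$. The first term is bounded by testing on $\mathbb T$. The sum of the terms $B(D_lf,D_lg)$ is bounded by Lemma 8 and Burkholder's inequality.

For the next sum, let $J=\xi+[m2^{-l},(m+1)2^{-l})$. The number $B(E_lf,\Delta_Jg)$ depends only on $l$ and the left endpoint of $J$. So its integral in $\xi$ is independent of $m$. Whether $J$ is good depends only on $(l,m)$. Therefore
$$\int_{\mathbb T}B(E_lf,D_lg)\,d\xi=\int_{\mathbb T}\sum_{J\in\mathcal D_l^\xi\text{ good}}B(E_lf,\pi_l^{-1}\Delta_Jg)\,d\xi .$$
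Sum over $l$ and apply Proposition 9 in each grid, noting that $G\le2Sg$.

The last sum in (8) is, up to complex conjugation, the same expression for the dual quadruple. ∎

It remains to prove Proposition 9. Fix the grid, and consider only arcs of level at most $N$.

## 6. Stopping arcs and positivity

For $L\in\mathcal D$ define the enlarged top
$$W_L=\{w:\ x_w\in3L,\ \ |L|/(8\lambda)<y_w\le|L|\}.$$
It is a union of boundedly many dyadic top halves, and $\sum_L1_{W_L}\lesssim1$. Put
$$\alpha_I=\langle|f|\rangle_I^\sigma,\qquad\delta_I=\langle f\rangle^\sigma_I-\langle f\rangle^\sigma_{I^{(1)}}\quad(I\ne\mathbb T).$$

We construct a finite family $\mathcal F$, starting from $\mathbb T$. The *stopping children* of $F\in\mathcal F$ are the maximal $L\subsetneq F$ that satisfy at least one of the following:

* **(a)** $\alpha_L>C_0\alpha_F$;
* **(b)** $\sum_{L\subseteq I\subsetneq F}|\delta_I|^2>C_0^2\alpha_F^2$;
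* **(c)** $\sigma(W_L\cap Q_F)>\eta\,\sigma(L)$.

Rule (c) is the top-half rule described in the introduction. The number $\eta>0$ is chosen in Lemma 10 and depends only on $s$.

On a box of type (a) or (b), one of $M^\sigma(f1_F)$ and $S(f1_F)$ exceeds $C_0\alpha_F$. By the weak type inequalities we can fix an absolute $C_0\ge1$ so that these children have total mass at most $\sigma(F)/2$. (If $\alpha_F=0$ there are no such children.)

For $F_0\in\mathcal F$, the finite sum $Y=\sum_{F\in\mathcal F,\,F\subseteq F_0}\sigma(F)$ therefore satisfies
$$Y\le\sigma(F_0)+\tfrac12Y+\eta^{-1}\sum_L\sigma(W_L\cap Q_{F_0}).$$
Hence $Y\lesssim\sigma(F_0)$. By Carleson's inequality,
$$\Phi:=\sum_{F\in\mathcal F}\alpha_F1_F\qquad\text{satisfies}\qquad\|\Phi\|_{L^p(\sigma)}\lesssim\|f\|_{L^p(\sigma)}. \tag{10}$$

Let $\pi(I)$ be the smallest member of $\mathcal F$ containing $I$. For $I\ne\mathbb T$, let $F(I)$ be the smallest member *strictly* containing $I$, and put
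$$c_I=\begin{cases}|\delta_I|,&I\notin\mathcal F,\\ \alpha_{F(I)},&I\in\mathcal F.\end{cases}$$
The arcs $I$ with $F(I)=F$ whose boxes contain a given point form a chain, and only the smallest of them can belong to $\mathcal F$. So rules (a) and (b) give
$$|\langle f\rangle^\sigma_I|\le C_0\alpha_{\pi(I)},\qquad\sum_{I:\,F(I)=F}c_I^21_I\le(C_0^2+1)\alpha_F^21_F . \tag{11}$$
The second inequality holds at every point of $\mathbb D$. In particular $\sum_Ic_I^21_I\lesssim\Phi^2$ and $c_I1_{F(I)}\lesssim\Phi$.

For $I\ne\mathbb T$ define the positive potential
$$U_I(z)=\int_{Q_{F(I)}\setminus Q_I}d(z,w)^{-s}\,d\sigma(w).$$
It is finite, since $d(z,w)\ge y_z$. The next lemma is the main step of the proof.

**Lemma 10.** *If $\eta=\eta(s)$ is small enough, the following holds. Let $J$ be good with $\omega(J)>0$. Let $j\ge r$, $I=J^{(j)}\ne\mathbb T$ and $F=F(I)$. Then*
$$\langle U_I\rangle^\omega_J\lesssim\langle t_F\rangle^\omega_J+\sum_{J'\sim J}\frac{|B(1_{J'},1_J)|}{\omega(J)}+\sum_{J\subseteq L\subseteq I}\frac{\sigma(Q_{3L}\cap Q_I)+\sigma(W_L\cap Q_F)}{|L|^s}. \tag{12}$$

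*Proof.* In this proof all constants depend only on $s$, and not on $\eta$. Fix $z\in Q_J$ and write $d=d(z,w)$. Let $\Gamma$ be the set of $w\in Q_F\setminus Q_I$ for which the hypothesis of (2) fails. Then
$$c_0U_I(z)\le\kappa\operatorname{Re}P((1_F-1_I)\sigma)(z)+C\int_\Gamma d^{-s}\,d\sigma. \tag{13}$$

*Covering $\Gamma$ by enlarged tops.* The part of $\Gamma$ where $d\ge|F|/\lambda$ contributes at most $\lambda^s\theta_F$ to the last integral.

Let $w\in\Gamma$ with $d<|F|/\lambda$. Then $|x_z-x_w|<1/\lambda$, so we must have $|x_z-x_w|<\lambda(y_z+y_w)$. By (9), $y_z\le d/(4\lambda)$. Thus
$$d<2\lambda(y_z+y_w)\le d/2+2\lambda y_w,$$
and so $y_w>d/(4\lambda)$. Let $L$ be the ancestor of $J$ with $|L|/2<d\le|L|$. Then $L\subsetneq F$ and $w\in W_L$. Consequently
$$\int_\Gamma d^{-s}\,d\sigma\le\lambda^s\theta_F+2^s\sum_{J\subseteq L\subsetneq F}\frac{\sigma(W_L\cap Q_F)}{|L|^s}. \tag{14}$$

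*Absorption.* An arc $L$ with $I\subsetneq L\subsetneq F$ lies in no stopping child of $F$, so it fails (c). Also $d\le3|L|$ for $w\in Q_L$. Summing geometric series, we get
$$\sum_{I\subsetneq L\subsetneq F}\frac{\sigma(W_L\cap Q_F)}{|L|^s}\le\eta\sum_{I\subsetneq L\subsetneq F}\frac{\sigma(I)+\sigma(Q_L\setminus Q_I)}{|L|^s}\le C\eta\,\big(\theta_I+U_I(z)\big).$$
For small $\eta$, the term $U_I(z)$ is absorbed by the left side of (13). Together with (14), this gives
$$\frac{c_0}2U_I(z)\le\kappa\operatorname{Re}P((1_F-1_I)\sigma)(z)+C\Big(\theta_F+\theta_I+\sum_{J\subseteq L\subseteq I}\frac{\sigma(W_L\cap Q_F)}{|L|^s}\Big). \tag{15}$$

*The term $P(1_I\sigma)$.* Write $1_I=\sum_{J'\sim J}1_{J'}+1_R$, where $R\subset Q_I$. For $w\in R$ we have $d>|J|$. Let $L$ be the smallest arc with $J\subseteq L\subseteq I$ and $|L|\ge d$, or let $L=I$ if there is none. Then $w\in Q_{3L}$ and $d>|L|/2$. Hence
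$$\theta_I+|P(1_R\sigma)(z)|\lesssim\sum_{J\subseteq L\subseteq I}|L|^{-s}\sigma(Q_{3L}\cap Q_I).$$

Insert this in (15), and use $|P(1_F\sigma)|+\theta_F=t_F$ on $Q_J$. Then average over $z\in Q_J$ with respect to $\omega$. The average of $P(1_{J'}\sigma)$ is $B(1_{J'},1_J)/\omega(J)$, and (12) follows. ∎

## 7. Proof of Proposition 9

Apply Lemma 8 with $\phi_l=E_lf-E_{\max(l-r,0)}f$. Since $\|(\phi_l)\|_{p,\sigma}\le r\|Sf\|_{L^p(\sigma)}$, we may replace $E_lf$ by $E_{\max(l-r,0)}f$ in the sum to be estimated.

The arcs of level less than $r$ then contribute at most
$$|\langle f\rangle^\sigma_{\mathbb T}|\,\|t_{\mathbb T}\|_{L^q(\omega)}\sqrt r\,\|G\|_{L^{q'}(\omega)}\lesssim\mathfrak C\|f\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}.$$
From now on $J$ is good, $r\le\ell(J)<N$ and $\omega(J)>0$. Put $J^\circ=J^{(r)}$.

### Decomposition

We claim that
$$E_{\ell(J)-r}f=\langle f\rangle^\sigma_{J^\circ}1_{\pi(J^\circ)}+\sum_{J^\circ\subseteq I\ne\mathbb T}(1-1_I)D_{\ell(I)-1}f+\rho_J, \tag{16}$$
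where
$$|\rho_J|\le C_0\sum_{J^\circ\subseteq I\ne\mathbb T}c_I\,(1_{F(I)}-1_I). \tag{17}$$

Let $F=\pi(J^\circ)$. Since $1_ID_{\ell(I)-1}f=\delta_I1_I$, formula (16) holds with
$$\rho_J=\langle f\rangle^\sigma_{\mathbb T}+\sum_{J^\circ\subseteq I\ne\mathbb T}\delta_I1_I-\langle f\rangle^\sigma_{J^\circ}1_F .$$
On $Q_F$ this equals $-\sum_{J^\circ\subseteq I\subsetneq F}\delta_I(1_F-1_I)$. These arcs $I$ have $F(I)=F$ and $c_I=|\delta_I|$, so (17) holds on $Q_F$.

A point $w\notin Q_F$ lies in $Q_{F(F')}\setminus Q_{F'}$ for some $F'\in\mathcal F$ with $F\subseteq F'\ne\mathbb T$. There $\rho_J(w)=\langle f\rangle_L^\sigma$, where $L$ is the smallest ancestor of $J$ with $w\in Q_L$. Since $\pi(L)=F(F')$, (11) gives $|\rho_J(w)|\le C_0c_{F'}$. This proves (17).

We will also use the following observation.

$(\ast)$ *If $F''\in\mathcal F$ lies $j+2$ generations below $F$ and $J\subseteq F''$, then neither $\pi(J^{(j)})$ nor $F(J^{(j)})$ equals $F$.*

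Indeed, the stopping child of $F$ containing $F''$ has length at least $2^{j+1}|J|$, so it strictly contains $J^{(j)}$.

We now pair each term of (16) with $g_J$ and sum over $J$.

### The first term

Put $b_F=1_FP(1_F\sigma)$ and
$$v_F=\alpha_F\Big(\sum_{J:\,\pi(J^\circ)=F}|\Delta^\omega_Jb_F|^2\Big)^{1/2}.$$
For $J\subseteq F$ we have $B(1_F,g_J)=\int(\Delta_J^\omega b_F)\,g_J\,d\omega$. By (11) and the Cauchy–Schwarz and Hölder inequalities, the total contribution is at most $C_0\|(v_F)\|_{q,\omega}\|G\|_{L^{q'}(\omega)}$.

The functions $v_F$ satisfy the norm hypothesis of (C) by Burkholder's inequality. By $(\ast)$, they satisfy the constancy hypothesis with $n=r+2$. So (C) and (10) give $\|(v_F)\|_{q,\omega}\lesssim\mathfrak C\|f\|_{L^p(\sigma)}$.

### The second term

Let $I=J^{(j)}\neq\mathbb T$ with $j\ge r$. For $z\in Q_J$ and $w\notin Q_I$, (9) and the choice of $\gamma$ give
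$$|J|\,d(z,w)^{-s-1}\le2^{-j/2}|I|^{-s}.$$
We use this bound for $w\in Q_{3I}\setminus Q_I$. By (1) and (5),
$$|B((1-1_I)D_{\ell(I)-1}f,g_J)|\lesssim2^{-j/2}\,\mathsf P_I(D_{\ell(I)-1}f)\,\|g_J\|_1 .$$
For fixed $j$, apply (6) with $\psi_I=\sum_{J:\,J^{(j)}=I}|g_J|$. These functions satisfy $\sum_I\psi_I^2\le G^2$. Summing over $j$ gives a bound $\lesssim\mathfrak C\|Sf\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}$, as required.

### The remainder

By (17) and (9), $\rho_J$ vanishes on $Q_{3J}$. Also $|J|/d(z,w)\le2^{-j/2}$ for $z\in Q_J$ and $w\notin Q_{J^{(j)}}$. Apply (1) and average over $z\in Q_J$. This gives
$$\sum_J|B(\rho_J,g_J)|\lesssim\sum_{j\ge r}2^{-j/2}X_j,\qquad X_j=\sum_{J:\,\ell(J)>j}c_{J^{(j)}}\langle U_{J^{(j)}}\rangle^\omega_J\|g_J\|_1 .$$
By (10), it is enough to prove
$$X_j\lesssim(j+2)\,\mathfrak C\,\|\Phi\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}. \tag{18}$$
Fix $j$ and write $I=J^{(j)}$. We insert the three terms of (12) in turn.

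**(i) The testing term.** Its contribution is at most $\|(v_F)\|_{q,\omega}\|G\|_{L^{q'}(\omega)}$, where now
$$v_F^2=\sum_{J:\,F(J^{(j)})=F}c_{J^{(j)}}^2\,(\langle t_F\rangle^\omega_J)^2\,1_J .$$
The arcs $J$ with a given $J^{(j)}$ are disjoint. So (11) gives $v_F\lesssim\alpha_FM^\omega(1_Ft_F)$ everywhere. By Doob's inequality and $(\ast)$, statement (C) applies with $n=j+2$. It gives the bound in (18).

**(ii) The neighbouring boxes.** Their contribution is
$$\sum_J\sum_{J'\sim J}c_I\,\langle|g_J|\rangle^\omega_J\,|B(1_{J'},1_J)|.$$
Since $J$ is good, each $J'$ lies in $I$. Hence
$$\sum_J\sum_{J'\sim J}c_I^21_{J'}\le3\sum_Ic_I^21_I\lesssim\Phi^2 .$$
By (B) and Stein's inequality, the contribution is $\lesssim\mathfrak C\|\Phi\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}$.

**(iii) The intermediate scales.** Fix $0\le i\le j$ and consider the terms with $L=J^{(i)}$. Then $I=L^{(j-i)}$ is determined by $L$. Put
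$$f_L=c_I\big(1_{Q_{3L}\cap Q_I}+1_{W_L\cap Q_{F(I)}}\big),\qquad\psi_L=\sum_{J:\,J^{(i)}=L}|g_J| .$$
These terms contribute at most
$$3^s\sum_L|3L|^{-s}\int_{Q_{3L}}f_L\,d\sigma\int_{Q_{3L}}\psi_L\,d\omega .$$
We have $\sum_L\psi_L^2\le G^2$. By (11),
$$\sum_Lf_L^2\lesssim\sum_Ic_I^21_I+\Phi^2\sum_L1_{W_L}\lesssim\Phi^2 .$$
By (A), each of the $j+1$ values of $i$ contributes $\lesssim\mathfrak C\|\Phi\|_{L^p(\sigma)}\|G\|_{L^{q'}(\omega)}$.

This proves (18), and hence Proposition 9 and Theorem 1. ∎

For Corollary 2, note that when $s=p=q=2$ the summands $\theta_I1_{3I}$ and their duals contribute a quantity comparable to $\sup_I(\sigma(I)\omega(I))^{1/2}|I|^{-2}$ to $\mathfrak T+\mathfrak T^*$.

## 8. Proof of Theorem 4

Let $s=2$ and $p=q\ge2$. Put $\Lambda(y)=\log(e/y)$ and
$$d\sigma=(y\Lambda(y))^{p'-1}\,dx\,dy,\qquad d\omega=\frac{dx\,dy}{y\Lambda(y)^2}.$$
If $|I|=h$, then $\omega(I)=h/\Lambda(h)$ and $\sigma(I)\approx h^{p'+1}\Lambda(h)^{p'-1}$.

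*Direct testing.* Since $\int_{\mathbb T}d(z,w)^{-2}dx_w\lesssim1/y_w$, we have $t_I\lesssim(h\Lambda(h))^{p'-1}$. Therefore
$$\int t_I^p\,d\omega\lesssim(h\Lambda(h))^{p'}\,\frac h{\Lambda(h)}\approx\sigma(I).$$

*Dual testing.* We have the identity
$$(1-z\bar w)^{-2}=(1-z\bar w)^{-1}+\frac i{2\pi}\,\partial_{x_w}(1-z\bar w)^{-1}.$$
Integrate it over $x_w\in I$, and then over $y_w\le h$. On $Q_{3I}$ this gives
$$t_I^*(z)\lesssim\frac1{\Lambda(h)}\Big(\frac1{y_z+\operatorname{dist}(x_z,\partial I)}+\log\Big(e+\frac h{y_z}\Big)\Big).$$
The $p'$-th power of the first summand in the bracket has $x$-integral $\lesssim y^{1-p'}$. So its $\sigma$-integral over $Q_{3I}$ is $\lesssim h\Lambda(h)^{p'-1}$. The corresponding integral for the second summand is $\lesssim\sigma(I)\lesssim h\Lambda(h)^{p'-1}$. Hence
$$\int(t_I^*)^{p'}d\sigma\lesssim h/\Lambda(h)=\omega(I).$$
Thus $\mathfrak T+\mathfrak T^*<\infty$ for every $p\ge2$.

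*Unboundedness for $p>2$.* Let
$$g=1_{\{y\le4^{-n}\}}\sum_{k=n}^{2n-1}e^{2\pi i2^kx}.$$
Since $p'<2$, orthogonality gives $\|g\|^{p'}_{L^{p'}(\omega)}\lesssim n^{p'/2-1}$.

For $n\le k<2n$, the Taylor coefficient of $z^{2^k}$ in $P(g\omega)$ is $\approx2^k/n$. Hence $\int_{\mathbb T}|P(g\omega)|^{p'}dx\gtrsim(2^k/n)^{p'}$ whenever $2^{-k-1}<y\le2^{-k}$. This annulus has $\sigma$-measure $\approx2^{-kp'}n^{p'-1}$. Summing over $k$ gives $\|P(g\omega)\|_{L^{p'}(\sigma)}\gtrsim1$. So $\mathfrak N^{p'}\gtrsim n^{1-p'/2}$ for every $n$, and $\mathfrak N=\infty$.

*The case $p=2$.* Theorem 1 gives $\mathfrak N<\infty$. On the other hand,
$$\int|K(z,w)|\,d\omega(w)\gtrsim\frac1{y_z\Lambda(y_z)},$$
and the right side is not in $L^2(\sigma)$. So the adjoint of the positive operator is unbounded, and hence so is $\Pi^+$. ∎
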